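# The probe complexity of local set cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider set cover with sets of size at most $\Delta$ and element frequencies at most $f$. We show that the probe complexity of local computation algorithms with approximation ratio $\alpha$ is $f^{\Theta(\log\Delta/\log\alpha)}$, up to factors polynomial in $\Delta$. This holds for $\ln\Delta+(\ln\Delta)^{0.9}\le\alpha\le\Delta^{1/100}$ and $f\le 2^{\sqrt\Delta}$. In particular, $O(\log d)$-approximate dominating set in graphs of maximum degree $d$ has probe complexity $d^{\Theta(\log d/\log\log d)}$. This answers two questions of Mitrović, Ramachandran, Rubinfeld and Singhal: their bound $f^{O(\log\Delta)}$ can be improved asymptotically in the exponent, but no $\mathrm{poly}(\Delta,f)$ algorithm exists.

## 1. Introduction

### 1.1 Model

An instance has $n$ elements and an indexed family of $m$ nonempty sets. Each set has at most $\Delta$ elements. Each element lies in at least one and at most $f$ sets. Let $\mathrm{OPT}$ be the minimum size of a cover and $\mathrm{OPT}^*$ the fractional optimum. Then
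$$\mathrm{OPT}\ge \mathrm{OPT}^*\ge n/\Delta\ge m/(\Delta f).\tag{1}$$

Algorithms know $n,m,\Delta,f$. A *probe* names any set or element and returns its adjacency list in the incidence graph. If probes return only one list entry, our lower bounds still hold and our upper bounds grow by a factor $\Delta+f$, which does not affect the statements.

A *local computation algorithm* (LCA) [RTVX] answers queries "is the set $S$ in the cover?" using adaptive probes and a random seed shared by all queries. Its complexity is the worst-case number of probes per query. It is *$\alpha$-approximate* if, with probability at least $2/3$, its answers describe a cover of size at most $\alpha\,\mathrm{OPT}$. An *$\alpha$-estimator* for a quantity $z$ outputs a number in $[z,\alpha z]$ with probability at least $2/3$.

### 1.2 Previous results

Nguyen and Onak [NO] and Yoshida, Yamamoto and Ito [YYI] simulated the greedy algorithm locally, the latter with $(\Delta f)^{O(\Delta)}$ probes. The other main bounds for ratio $O(\log\Delta)$ are as follows.

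| Source | Probes |
|---|---|
| Parnas and Ron [PR], applied to Kuhn, Moscibroda and Wattenhofer [KMW] | $(\Delta f)^{O(\log\Delta\log f)}$ |
| Grunau, Mitrović, Rubinfeld and Vakilian [GMRV] | $\Delta^{O(\log\Delta)}f^{O(\log\Delta(\log\log\Delta+\log\log f))}$ |
| Mitrović, Ramachandran, Rubinfeld and Singhal [MRRS], the best previous bound | $f^{O(\log\Delta)}$ |
| **This paper** (tight, up to $\mathrm{poly}(\Delta)$ factors) | $f^{\Theta(\log\Delta/\log\log\Delta)}$ |

The authors of [MRRS] ask whether $\mathrm{poly}(\Delta,f)$ probes suffice, and whether even $2^{o(\log\Delta\log f)}$ probes do.

The known superpolynomial lower bounds concern other settings. Behnezhad, Roghani and Rubinstein [BRR] prove $d^{\Omega(1/\varepsilon)}$ for matching with additive error $\varepsilon n$. Azarmehr, Behnezhad, Ghafari and Sudan [ABGS] prove $d^{\Omega(\log d/\log\log d)}$ for constant-factor matching and vertex cover, but only against *non-adaptive* LCAs. Adaptive LCAs solve those problems with polynomially many probes.

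### 1.3 New results

Throughout, $\Delta$ and $d$ exceed a sufficiently large absolute constant, and all implicit constants are absolute.

**Theorem 1 (upper bound).** Let $f\ge2$ and $\ln\Delta+(\ln\Delta)^{0.9}\le\alpha\le\Delta$. There is
$$Q=\Delta^{O(1)}f^{O(\log\Delta/\log\alpha)}$$
for which the following algorithms exist.

- (a) An LCA with $Q$ probes and $Q\log n$ random bits that always describes a cover, of expected size at most $\alpha\,\mathrm{OPT}^*$.
- (b) For each $0<\zeta\le1/3$, an LCA with $Q\log^2(1/\zeta)$ probes that always describes a cover, of size at most $\alpha\,\mathrm{OPT}^*$ with probability at least $1-\zeta$.
- (c) An $\alpha$-estimator for both $\mathrm{OPT}$ and $\mathrm{OPT}^*$ with $Q$ probes.

**Theorem 2 (lower bound).** Let $(\ln\Delta)^6\le f\le2^{\sqrt\Delta}$ and $1\le\alpha\le\Delta^{1/100}$. Every $\alpha$-approximate LCA, and every $\alpha$-estimator for $\mathrm{OPT}$ or $\mathrm{OPT}^*$, needs
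$$\Delta^{-3}f^{\Omega(\log\Delta/\log(\alpha\log\Delta))}$$
probes. The bound also holds for LCAs that always describe a cover and have expected ratio $\alpha$. It holds for arbitrarily large $n$, and already for some $n$ with $\log n=O(\log\Delta\log f)$.

Thus no polylogarithmic approximation is possible with $\mathrm{poly}(\Delta,f,\log n)$ probes, even for the value of the linear program.

**Corollary 3.** For $2\le f\le2^{\sqrt\Delta}$ and $\ln\Delta+(\ln\Delta)^{0.9}\le\alpha\le\Delta^{1/100}$, the optimal probe complexity of $\alpha$-approximate LCAs and of $\alpha$-estimators lies between $\Delta^{-O(1)}f^{\Omega(\log\Delta/\log\alpha)}$ and $\Delta^{O(1)}f^{O(\log\Delta/\log\alpha)}$.

This follows from the two theorems, since the lower bound is trivial when $f<(\ln\Delta)^6$. For $f=\mathrm{polylog}\,\Delta$, Theorem 1 gives $\mathrm{poly}(\Delta)$ probes, where [MRRS] gives $\Delta^{O(\log\log\Delta)}$.

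**Corollary 4.** Consider minimum dominating set in graphs of maximum degree $d$.

- (a) For $\ln d+2(\ln d)^{0.9}\le\alpha\le d^{1/300}$, the optimal probe complexity of $\alpha$-approximate LCAs and of $\alpha$-estimators is $d^{\Theta(\log d/\log\alpha)}$.
- (b) Expected ratio $(1+o(1))\ln d$ is achievable in $O((\log d/\log\log d)^2)$ rounds of the LOCAL model.

Part (b) improves the $O(\log^2d)$ rounds of [KMW]. Its leading constant is optimal: ratio $(1-\varepsilon)\ln d$ requires a number of rounds that grows with $n$ [FHY].

### 1.4 Ideas and credit

The algorithm builds on the idea that Levi, Rubinfeld and Yodpinyanee [LRY] used for approximate matching. Take a recursive local simulation that is usually cheap, and abort it when it exceeds a budget. Charge the aborted items to a trivial bound on the optimum, such as (1). The bounded simulation needs only a short seed, and a good seed can be found by testing candidates on a random sample.

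We apply this truncation at every level of a recursion that filters neighbours one round at a time, as in [KMNT, Gha, MRRS]. Related budget tests appear in [GMRV].

The process we simulate is new. It has $O(\log\Delta\log f/\log^2\alpha)$ rounds when $f\ge\alpha$, and each round costs a factor $\mathrm{poly}(\alpha)$ in probes. Uncovered elements carry rising prices, as in the dual analysis of the greedy algorithm. Each set has two multiplicative weights. A fast weight keeps the total price in the set below a loose cap. Given that cap, a slow weight controls the time average of the total price, which determines the approximation ratio. The slow weight is similar in spirit to the LearnOrCover algorithm of [GKL].

The lower bound is a separate argument. It hides useful sets among decoys in a hierarchy of levels, a theme also present in [BRR]. Its main step is a coupling inequality that holds conditionally on every possible view of the algorithm (Lemma 11), which is what handles adaptivity.

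We use two standard bounds. If $X$ is a sum of independent indicators with mean $\mu$, then for integers $\kappa\ge1$ and reals $y>0$,
$$\Pr[X\ge\kappa]\le(e\mu/\kappa)^\kappa,\qquad \Pr[X\le\mu-y]\le e^{-y^2/(2\mu)}.\tag{2}$$

## 2. Proof of Theorem 1

### 2.1 Parameters

Put $K=\lceil(\alpha-\ln\Delta)^{0.3}\rceil$. Then $K$ is large, and
$$\ln\Delta\le K^4,\qquad K\le\Delta,\qquad \log K=\Theta(\log\alpha),\qquad K^3=o(\alpha-\ln\Delta).$$
Replace the frequency bound $f$ by $\max(f,K^{20})$. This changes $f^{O(\log\Delta/\log K)}$ by a factor $\Delta^{O(1)}$. Define
$$b=K^8,\qquad D=K^{11},\qquad \theta=f^{-2},\qquad h=\Big\lceil\frac{15\ln f}{\ln K}\Big\rceil,\qquad R=2(h+1)\Big\lceil\frac{\ln\Delta}{\ln K}\Big\rceil,$$
$$T=bR,\qquad \delta=\frac{\ln\Delta}{R},\qquad \eta=\frac\delta b,\qquad w_t=\frac{e^{\eta t}}{\Delta}\quad(0\le t\le T).$$
The *price* $w_t$ rises from $1/\Delta$ to $1$. We have $R=O(\ln\Delta\ln f/\ln^2K)$. Hence $R=O(K^4\ln f)$ and $1/\eta=O(K^8\ln f)$. Together with $f\ge K^{20}$ and the definitions, this gives
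$$(h+1)\delta\le\tfrac12\ln K,\quad \delta\ln f\le\ln^2K,\quad \frac Rh\le8\ln\Delta,\quad R\le \frac f2,\quad \frac{2K}{f}\le\eta\le\frac1K.\tag{3}$$

### 2.2 The process

There are $R$ rounds. Round $i$ consists of the *ticks* $I_i=\{(i-1)b+1,\dots,ib\}$. For each set $S$, element $v\in S$ and tick $t$, take independent uniform variables $r_{S,t},r_{S,v,t}\in[0,1)$. Those with $t\in I_i$ are the variables of round $i$.

Let $U_t$ denote the elements that are *live* after tick $t$. Initially $U_0$ contains all elements.

In round $i$, each set has two weights $p^\lambda_{S,i}$: a slow one with $\lambda=K^{-2}$ and a fast one with $\lambda=1/2$. Both equal $0$ for $i=1$. Let $a_{S,i}$ be their sum, and let $A_{S,i}=a_{S,i}+2\theta$. Round $i$ has four steps.

1. **Element budgets.** For $1\le j\le i$ define
$$C_{v,i,j}=\{(S,t):S\ni v,\ t\in I_i,\ r_{S,t}<(2K)^{i-j}A_{S,j}\}.$$
An element $v\in U_{(i-1)b}$ *aborts* if $|C_{v,i,j}|>D^{i-j+1}$ for some $j<i$.

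2. **Purchases.** The set $S$ is *bought* at tick $t\in I_i$ if $r_{S,t}<a_{S,i}$. A set may be bought repeatedly. Let $U_t$ consist of the elements that have not aborted in rounds $1,\dots,i$ and lie in no set bought by tick $t$.

3. **Estimates.** For $1\le j\le i$ define
$$B_{S,i,j}=\{(v,t):v\in S\cap U_{(j-1)b},\ t\in I_i,\ r_{S,v,t}<w_t\}.$$
Let $X_{S,i}$ count the pairs $(v,t)\in B_{S,i,i}$ with $v\in U_t$. If $|B_{S,i,j}|>D^{i-j+1}$ for some $j\le i$, set $\ell_{S,i}=0$. Otherwise set $\ell_{S,i}=\min(2K,X_{S,i}/b)$.

4. **Update.** For both values of $\lambda$, set
$$p^\lambda_{S,i+1}=(1-\lambda)p^\lambda_{S,i}+\lambda(p^\lambda_{S,i}+\theta)\ell_{S,i}.\tag{4}$$

The output $\mathcal C$ contains every bought set. It also contains the first set in the list of each element that aborted or lies in $U_T$. So $\mathcal C$ is a cover for every value of the random variables.

Define the *load* $L_{S,t}=w_t|S\cap U_t|$. Let $\mathcal G_i$ be the $\sigma$-field generated by the variables of rounds before $i$ and the variables $r_{S,t}$ of round $i$. It determines all weights of round $i$ and all $U_t$ with $t\le ib$. The variables $r_{S,v,t}$ of round $i$ are independent of it. Therefore
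$$\mathbb E[b\,\ell_{S,i}\mid\mathcal G_i]\le\mathbb E[X_{S,i}\mid\mathcal G_i]=\sum_{t\in I_i}L_{S,t}.\tag{5}$$

### 2.3 Local simulation

**Lemma 5.** For every value of the random variables, membership in $\mathcal C$ can be decided with at most $(\Delta+1)D^{5R}$ probes.

*Proof.* Since $\lambda\ell_{S,j}\le K$, (4) gives $A_{S,j+1}\le2KA_{S,j}$. Hence $C_{v,i,j+1}\subseteq C_{v,i,j}$. Also $B_{S,i,j+1}\subseteq B_{S,i,j}$.

We define two procedures. $\mathrm{Elem}(v,i)$ determines whether $v$ has aborted by round $i$, and whether $v\in U_t$ for each $t\le ib$. $\mathrm{Set}(S,i)$ determines the weights of $S$ in rounds $1,\dots,i+1$. Both are trivial for $i=0$.

$\mathrm{Elem}(v,i)$ calls $\mathrm{Elem}(v,i-1)$ and stops if $v$ is no longer live. Otherwise it probes $v$ and computes $C_{v,i,1}$, using $A_{S,1}=2\theta$. For $j=1,\dots,i-1$, it checks the budget for $C_{v,i,j}$ and reports an abort if the budget is exceeded. If not, it calls $\mathrm{Set}(S,j)$ for every $(S,t)\in C_{v,i,j}$, which determines $C_{v,i,j+1}$. At the end it knows $C_{v,i,i}$ and the values $a_{S,i}$ for its pairs. These pairs include all purchases in round $i$ of sets containing $v$.

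$\mathrm{Set}(S,i)$ calls $\mathrm{Set}(S,i-1)$, probes $S$ and computes $B_{S,i,1}$. For $j=1,\dots,i$, it checks the budget for $B_{S,i,j}$ and leaves the loop with $\ell_{S,i}=0$ if the budget is exceeded. If not, it calls $\mathrm{Elem}(v,j)$ for every $(v,t)\in B_{S,i,j}$. This determines $B_{S,i,j+1}$ when $j<i$, and $X_{S,i}$ when $j=i$. It then applies (4).

Let $c_i$ and $c_i'$ be the maximum numbers of nontrivial calls in the recursion trees of $\mathrm{Elem}(\cdot,i)$ and $\mathrm{Set}(\cdot,i)$. Each call makes at most one probe. We have $c_0=c_0'=0$ and
$$c_i\le1+c_{i-1}+\sum_{j<i}D^{i-j+1}c'_j,\qquad c'_i\le1+c'_{i-1}+\sum_{j\le i}D^{i-j+1}c_j.$$
By induction, $c_i\le D^{5i-2}$ and $c'_i\le D^{5i}$, because the two sums are at most $2D^{5i-3}$ and $2D^{5i-1}$.

To answer the query $S$, call $\mathrm{Set}(S,R)$, and call $\mathrm{Elem}(v,R)$ for all $v\in S$. ∎

Note that $D^{5R}=\exp(55R\ln K)=f^{O(\log\Delta/\log K)}$.

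### 2.4 The size of the cover

For an element $v$, let $\sigma_v$ be the first tick at which a set containing $v$ is bought, or $\infty$ if there is none. Put
$$a_i(v)=\sum_{S\ni v}a_{S,i},\qquad A_i(v)=\sum_{S\ni v}A_{S,i}\le a_i(v)+2/f.$$
Fix $t\in I_i$ and condition on the variables of all earlier ticks. The probability $\pi$ that no set containing $v$ is bought at tick $t$ satisfies $\pi\le e^{-a_i(v)}\le1/(1+a_i(v))$. Thus $a_i(v)\pi\le1-\pi$, and
$$\mathbb E\big[a_i(v)\mathbf 1\{\sigma_v>t\}\big]\le\Pr[\sigma_v=t].\tag{6}$$

**Lemma 6.** Each element aborts with probability at most $1/\Delta$.

*Proof.* If $v$ aborts in round $i$ because of the index $j<i$, then $\sigma_v>jb$.

First consider aborts with $A_j(v)>1$. Let $J$ be the first round with $A_J(v)>1$. Such an abort requires that no set containing $v$ is bought in round $J$. The event $\{J=j'\}$ is determined before round $j'$, and $a_J(v)\ge1/2$. So these aborts have total probability at most $e^{-b/2}$.

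Now fix $j<i$, condition on the rounds before $i$, and suppose that $A_j(v)\le1$ and $\sigma_v>jb$. Put $\kappa=D^{i-j+1}$. Then $|C_{v,i,j}|$ is a sum of independent indicators with mean at most $b(2K)^{i-j}A_j(v)\le\kappa A_j(v)/6$. By (2), it exceeds $\kappa$ with probability at most $2^{-\kappa}A_j(v)$. Summing over $i$ and $j$, and using (6) with $t=jb$, gives at most
$$2^{-D}\sum_j\mathbb E\big[A_j(v)\mathbf 1\{\sigma_v>jb\}\big]\le2^{-D}(1+2R/f)\le2^{1-D}.$$
Finally, $e^{-b/2}+2^{1-D}\le1/\Delta$, because $b,D\ge K^4\ln\Delta$. ∎

**Lemma 7.** With $Y_t=w_t|U_t|$,
$$\mathbb E|\mathcal C|\le\frac{4n}\Delta+\Big(1+\frac2K\Big)\eta\sum_{t=1}^T\mathbb EY_t.$$

*Proof.* Each weight starts at zero and stays nonnegative. Summing (4) over $i\le R$ therefore gives $\sum_ip^\lambda_{S,i}\le\sum_i(p^\lambda_{S,i}+\theta)\ell_{S,i}$. Adding this for both values of $\lambda$,
$$\sum_ia_{S,i}\le\sum_iA_{S,i}\ell_{S,i}.$$
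Apply (5), and then (6), noting that $v\in U_t$ implies $\sigma_v>t$. The expected number of purchases is at most
$$\begin{aligned}
b\sum_{S,i}\mathbb Ea_{S,i}&\le\sum_{S,i}\sum_{t\in I_i}\mathbb E[A_{S,i}L_{S,t}]
=\sum_{v,i}\sum_{t\in I_i}w_t\,\mathbb E\big[A_i(v)\mathbf 1\{v\in U_t\}\big]\\
&\le\sum_v\sum_{t=1}^Tw_t\Pr[\sigma_v=t]+\frac2f\sum_{t=1}^T\mathbb EY_t.
\end{aligned}$$
An element adds its first set only if it aborts or $\sigma_v=\infty$. Since $w_T=1$,
$$\mathbb E|\mathcal C|\le\sum_v\Big(\mathbb Ew_{\min(\sigma_v,T)}+\Pr[v\text{ aborts}]\Big)+\frac2f\sum_{t=1}^T\mathbb EY_t.$$
If $v$ never aborts, then
$$w_{\min(\sigma_v,T)}=w_0+(e^\eta-1)\sum_{t=0}^{T-1}w_t\mathbf 1\{v\in U_t\}.$$
If it aborts, the left side is at most $1$. By Lemma 6,
$$\mathbb E|\mathcal C|\le\frac{3n}\Delta+(e^\eta-1)\sum_{t=0}^{T-1}\mathbb EY_t+\frac2f\sum_{t=1}^T\mathbb EY_t.$$
To finish, use $Y_0=n/\Delta$, $\;e^\eta-1\le\eta(1+1/K)\le1$, and $2/f\le\eta/K$. ∎

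**Lemma 8.** Every set $S$ satisfies $\eta\sum_{t=1}^T\mathbb EL_{S,t}\le\ln\Delta+O(K^3)$.

*Proof.* We drop the subscript $S$. Let $\bar L_i=b^{-1}\sum_{t\in I_i}L_t$. Let $\mathcal L_i\in\mathcal G_i$ be the event that $L_t\le K$ for all $t\le ib$. Call round $i$ *bad* if $\mathcal L_i$ holds and $\ell_i<\bar L_i-1/K$. Let $Z$ be the number of bad rounds. By (4), the quantity $P^\lambda_i=p^\lambda_i+\theta\ge\theta$ satisfies
$$P^\lambda_{i+1}\ge P^\lambda_i\big(1+\lambda(\ell_i-1)\big).\tag{7}$$

*Step 1: bad rounds are rare.* Condition on $\mathcal G_i$ and suppose $\mathcal L_i$ holds. Then $|B_{S,i,j}|$ is a sum of independent indicators with mean at most
$$b\,e^{\delta(i-j+1)}L_{(j-1)b}\le bK^{i-j+2}\le D^{i-j+1}/6.$$
By (2), some budget in step 3 of the process is exceeded with probability at most $2^{1-D}$. Also $X_{S,i}$ has mean $b\bar L_i\le bK$. It falls below its mean by more than $b/K$ with probability at most $e^{-K^5/2}$. If neither event happens, the round is not bad. Since $K^4\ge\ln\Delta$, we get $\mathbb EZ\le R\Delta^{-4}$.

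*Step 2: the fast weight caps the load.* We claim that $Z\le h/2$ implies $\mathcal L_R$. Suppose instead that $Z\le h/2$ and that $t^*\in I_{i^*}$ is the first tick with $L_{t^*}>K$.

The live set only shrinks, so $L_t\ge e^{-\eta(t^*-t)}L_{t^*}$ for $t\le t^*$. Since $L_0\le1$, we have $i^*\delta>\ln K$, and (3) gives $i^*>h+1$. Again by (3), all loads in the $h$ rounds before $i^*$ lie in $[\sqrt K,K]$, and $\mathcal L_i$ holds for each of these rounds.

By (7), each of these rounds multiplies $P^{1/2}$ by at least $1/2$. Each one that is not bad multiplies it by at least $\sqrt K/2$. Thus
$$P^{1/2}_{i^*}\ge\theta\,2^{-h}K^{h/4}\ge\theta K^{h/5}\ge\theta f^3=f.$$
So $a_{S,i^*}\ge1$, and $S$ is bought at the first tick of round $i^*$. Then $L_{t^*}=0$, a contradiction.

By Markov's inequality and (3), $\mathcal L_R$ therefore fails with probability at most $2R\Delta^{-4}/h\le\Delta^{-2}$.

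*Step 3: the slow weight controls the average.* Let $\lambda=K^{-2}$. If $p_i^\lambda\ge1$, then $S$ is bought at the first tick of round $i$, so $\ell_i=0$ and the weight decreases. If $p_i^\lambda<1$, then $p^\lambda_{i+1}\le1+4K\lambda\le2$. Hence $P^\lambda_{R+1}/P^\lambda_1\le3f^2\le f^3$.

Take logarithms in (7). Use $\ln(1+x)\ge x-x^2$ for $x\ge-1/2$, and $(\ell_i-1)^2\le2K\ell_i+1$. This gives
$$3\ln f\ge\lambda\sum_{i=1}^R\big[(1-2/K)\ell_i-(1+\lambda)\big].$$
So $\sum_i\ell_i\le(1+O(1/K))R+O(K^2\ln f)$ in every execution.

On $\mathcal L_R$ we have $\sum_i\bar L_i\le\sum_i\ell_i+R/K+KZ$. In all cases $\sum_i\bar L_i\le\Delta R$. Steps 1 and 2, with $K\le\Delta$, now give
$$\mathbb E\sum_i\bar L_i\le(1+O(1/K))R+O(K^2\ln f).$$
Multiplying by $\delta=\eta b$ and using (3),
$$\eta\sum_t\mathbb EL_t\le(1+O(1/K))\ln\Delta+O(K^2\ln^2K)=\ln\Delta+O(K^3).\qquad∎$$

Let $x^*$ be an optimal fractional cover. Then $Y_t\le\sum_Sx^*_SL_{S,t}$. Lemmas 7 and 8, together with (1), yield
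$$\mathbb E|\mathcal C|\le(\ln\Delta+O(K^3))\,\mathrm{OPT}^*\le(\alpha-2)\,\mathrm{OPT}^*.\tag{8}$$

### 2.5 Short seeds and high probability

A query reads only variables of sets within distance $O(R)$ of the queried set. There are $(\Delta f)^{O(R)}$ such variables. Each is used only in comparisons with at most $R+1$ thresholds. These thresholds are determined by earlier rounds, so they are independent of the variable.

Truncate all variables to $\beta$ bits. The execution of the query is unchanged unless one of these variables is within $2^{-\beta}$ of one of its thresholds. For a suitable $\beta=O(R\log(\Delta f))$, this has probability at most $1/(\Delta f)$. By (1) and (8), the expected size after truncation is at most $(\alpha-1)\mathrm{OPT}^*$.

By the proof of Lemma 5, a query reads at most $\kappa=T+b(\Delta+f)(\Delta+1)D^{5R}$ variables. The distribution of its answer is therefore unchanged if the truncated variables are only $\kappa$-wise independent. By linearity, so is the expected size of the cover. A random polynomial of degree less than $\kappa$ over a binary field supplies such variables from $O(\kappa(\beta+\log(n\Delta fT)))$ bits. This proves (a).

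For (b) and (c) we test seeds as in [LRY]. Let $\varepsilon=1/(10\Delta)$ and draw $\lceil2\varepsilon^{-1}\ln(2/\zeta)\rceil$ independent seeds. By Markov's inequality, each gives a cover of size at most $(1+\varepsilon)(\alpha-1)\mathrm{OPT}^*$ with probability at least $\varepsilon/2$. So at least one does, with probability at least $1-\zeta/2$.

Every seed gives a cover, which by (1) contains at least a $1/(\Delta f)$ fraction of the sets. Query $O(\Delta f\varepsilon^{-2}\log(\Delta/\zeta))$ uniformly random sets under each seed. By the Chernoff bound, with probability at least $1-\zeta/2$, this estimates all the sizes within a factor $1+\varepsilon$. Use the seed with the smallest estimate. All these random choices come from the shared randomness, so every query selects the same seed.

The selected cover has size at most $(1+\varepsilon)^3(\alpha-1)\mathrm{OPT}^*\le\alpha\,\mathrm{OPT}^*$. The smallest estimate, multiplied by $1+\varepsilon$, lies in $[\mathrm{OPT},\alpha\,\mathrm{OPT}^*]$. The additional factor $\mathrm{poly}(\Delta,f)$ is absorbed into $Q$. This proves Theorem 1. ∎

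## 3. Proof of Theorem 2

Notation in this section is independent of Section 2.

### 3.1 Two distributions

Set
$$\Lambda=\lceil\ln\Delta\rceil,\qquad H=\lceil\log_2f\rceil,\qquad M=\lceil10^5\alpha\Lambda^2\rceil.$$
Let $k$ be the largest integer with $HM^{k+1}\le\Delta$, and let $g=\lfloor(f-1)/(k\Lambda)\rfloor$. The hypotheses give $M\le\Delta^{1/70}$ and $H\le2\sqrt\Delta$. Consequently
$$30\le k\le\Lambda,\qquad k=\Theta\Big(\frac{\log\Delta}{\log(\alpha\log\Delta)}\Big),\qquad g\ge\sqrt f.\tag{9}$$

For $0\le j\le k$, put $s_j=HM^{k+1-j}\le\Delta$. Let $N$ be any positive multiple of $g^ks_0$, and define
$$n_j=NM^{k-j},\qquad n=\sum_{j=0}^kn_j,\qquad u=\frac{n_j}{s_j}=\frac N{HM}.$$
Then $n_0\ge3n/4$ and $n\le2u\Delta$.

Divide the $n$ elements uniformly at random into *levels* $0,\dots,k$ of sizes $n_0,\dots,n_k$. Given the levels, we build independent *layers*. There is one layer of *class* $0$, and there are $g\Lambda$ layers of each class $j=1,\dots,k$. Each layer first divides the elements into *parts*.

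- In class $0$, each level is a part.
- In class $j\ge1$, each of the levels $0,\dots,j-2$ is a part. A uniformly random subset of level $j$ of size $n_j/g$ is the *special* part. All remaining elements form the *mixed* part. These have levels at least $j-1$.

Each part in a class-$j$ layer is then partitioned uniformly at random into *blocks* of size $s_j$. The choice of $N$ makes every part size divisible by $s_j$.

The sets of the instance are all blocks of classes $1,\dots,k$, together with the class-$0$ blocks inside level $0$. The frequency is at most $1+kg\Lambda\le f$. A set is named by its layer and an index, and the indices within each layer are assigned in uniformly random order. Adjacency lists are sorted by name.

This defines the distribution YES. The distribution NO is the same, except that **layers of class $k$ have no special part**. Both distributions use the same element names and set names.

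**Lemma 9.** Let $z=200\Lambda^2u$. Under YES, $\mathrm{OPT}\le z$ with probability at least $0.99$. Under NO, $\mathrm{OPT}^*\ge40\alpha z$ with probability at least $0.99$.

*Proof.* Under YES, take the $u$ sets of class $0$ and all $k\Lambda u$ special blocks. An element is missed with probability at most $(1-1/g)^{g\Lambda}\le1/\Delta$. Add one set for each missed element. This shows $\mathbb E\,\mathrm{OPT}\le(3+k\Lambda)u\le2\Lambda^2u$, and Markov's inequality applies.

Under NO, fix an element $v$ of level $k$ and a layer of class $j\ge1$. The element lies in the mixed part. That part has at least $n_{j-1}$ elements, of which $N$ have level $k$. The probability that the block of $v$ contains at least $6H$ other level-$k$ elements is at most
$$\binom{s_j-1}{6H}\Big(\frac N{n_{j-1}}\Big)^{6H}\le\frac{H^{6H}}{(6H)!}\le2^{-6H}\le f^{-6}.$$
Call $v$ *crowded* if this happens in some layer of positive class. This has probability at most $f^{-5}$. By Markov's inequality, with probability at least $0.99$, at least $N/2$ level-$k$ elements are not crowded.

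Every set contains at most $6H$ of these elements. Hence $\mathrm{OPT}^*\ge N/(12H)=Mu/12\ge40\alpha z$. ∎

### 3.2 Reduction to a random forest

The *colour* of an element records whether its level is $0$. A *block query* names an element and a layer. It returns the block containing that element in that layer, with the colours of all its members. We first bound the power of block queries. We may assume that an algorithm never asks for a block it has already received.

Let $\mu(a)=n_a/n$. For a part $P$ of a layer, let $\pi(P\mid a)$ be the fraction of level $a$ that lies in $P$. Let
$$\nu_P(a)=n_a\pi(P\mid a)/|P|$$
be the distribution of levels in $P$. Within each of YES and NO, these numbers are deterministic.

The *ideal oracle* keeps hidden levels for the elements seen so far. It answers a query on an element $v$ and a class-$j$ layer as follows.

1. If $v$ has not been seen, draw its level from $\mu$.
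2. Draw a part $P$ from $\pi(\cdot\mid\mathrm{level}(v))$.
3. Create the other $s_j-1$ members of the block. Give them independent levels from $\nu_P$ and independent uniform names from $[n]$.

If a newly drawn name repeats any earlier name, the execution stops with a *collision*.

**Lemma 10.** Suppose an algorithm makes at most $q$ block queries, and put $V=q\Delta$. For each of YES and NO, its transcripts under the real and ideal oracles are within total variation distance $3gV^2/N$.

*Proof.* We may assume that the algorithm is deterministic and that $gV\le N$. Extend each transcript by the levels of all seen elements and the parts of all returned blocks.

Consider an extended ideal transcript without a collision. It contains at most $V$ elements and at most $V$ element–block incidences. Its blocks in any one layer are disjoint. Write $P_B$ for the part of a block $B$. Since $\nu_P(a)/n=\mu(a)\pi(P\mid a)/|P|$, the ideal probability of the transcript is
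$$\prod_{v\text{ seen}}\mu(\mathrm{level}(v))\ \prod_{B}\Bigg[\frac{(|B|-1)!}{|P_B|^{|B|-1}}\prod_{v\in B}\pi(P_B\mid\mathrm{level}(v))\Bigg].\tag{10}$$

Under the real oracle, the transcript occurs exactly when the levels, part memberships and blocks are as specified. Expose these one at a time, in that order.

- Each specified level $a$ has conditional probability at least $(n_a-V)/n\ge\mu(a)(1-V/N)$.
- Each specified part membership has conditional probability at least $\pi(P\mid a)-V/n_a\ge\pi(P\mid a)(1-gV/N)$. Here we use that nonzero values of $\pi$ are at least $1/g$.
- Each specified block has conditional probability at least $\binom{|P|-1}{|B|-1}^{-1}\ge(|B|-1)!/|P|^{|B|-1}$.

So the real probability is at least $(1-gV/N)^{2V}\ge1-2gV^2/N$ times (10). The ideal probability of a collision is at most $V^2/n$. Adding the two errors proves the lemma. ∎

Under the ideal oracle, names are drawn independently of levels, so the algorithm could generate them itself. What remains is the exploration of a forest of fixed shape. Roots have independent levels from $\mu$. Each node has one group of children for each layer other than the layer that created it. The levels in a group are generated from the parent's level by steps 2 and 3. We call this the *YES rule* or the *NO rule*, according to the distribution. The algorithm sees only colours.

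### 3.3 The coupling inequality

Take two copies of a tree in this forest, both generated by the NO rule, with root levels $a$ and $a'$. We couple them recursively.

If $a=a'$, make the copies identical. Otherwise let $i=\min(a,a')<k$. Treat the groups of children independently, according to the class $j$ of their layer.

- **Case $1\le j<i$.** Both roots use the mixed part. Give the two groups identical levels.
- **Case $j=0$ or $j>i$.** Generate the two groups independently. All children in both copies have level at least $i$. Indeed, a child either inherits its parent's level, or $j>i$ and its level is at least $j-1$.
- **Case $j=i\ge1$.** Draw the children of the higher-level root from the mixed distribution. Toss an independent coin with heads probability $1/g$. On tails, give the children of the lower-level root the same levels. On heads, give them all level $i$. All children have level at least $i-1$.

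Then couple the subtrees of corresponding children recursively and independently. Each copy has the correct marginal law.

**Lemma 11.** Let $\chi$ prescribe colours on any finite set of nodes, and let $E$ be the event that *both* copies agree with $\chi$. For a node $x$, let $D_x$ be the event that its colours in the two copies differ. Then
$$\Pr[E\cap D_x]\le g^{-\min(a,a')}\Pr[E].$$

*Proof.* We use induction on the depth of $x$. If $a=a'$, the left side is zero. If $i=\min(a,a')=0$, the claim is trivial. So assume $a\ne a'$ and $i\ge1$. The two roots then have the same colour, which settles depth $0$.

A *branch* is one group of children together with all their descendants. Branches are independent, and $E$ is an intersection of conditions on the root and on the separate branches. It therefore suffices to prove the inequality for the condition $E'$ on the branch containing $x$. Let $j$ be the class of that branch.

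If $1\le j<i$, the two copies of the branch are identical, and $D_x$ is impossible.

If $j=0$ or $j>i$, condition on the levels of the children in both copies. Their subtrees are then independent, and all these levels are at least $i$. Apply the induction hypothesis to the subtree containing $x$, and average over the levels. This gives $\Pr[E'\cap D_x]\le g^{-i}\Pr[E']$.

If $j=i$, then $D_x$ requires heads. The same conditioning argument, now with levels at least $i-1$, gives
$$\Pr[E'\cap D_x]\le\frac1g\cdot g^{-(i-1)}\Pr[E'\mid\text{heads}].$$
Let $F$ be the event that the copy with the higher-level root agrees with $\chi$ on this branch. The law of that copy does not depend on the coin. On tails, the two copies of the branch are identical. Hence
$$\Pr[E'\mid\text{heads}]\le\Pr[F\mid\text{heads}]=\Pr[F\mid\text{tails}]=\Pr[E'\mid\text{tails}].$$
It follows that $\Pr[E'\mid\text{heads}]\le\Pr[E']$, which completes the induction. ∎

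The *advantage* of an algorithm is the absolute difference between its acceptance probabilities under YES and NO.

**Lemma 12.** An algorithm with at most $q$ block queries has advantage at most $7q^2\Delta^2g^{1-k}$.

*Proof.* First work in the forest, and fix the algorithm's coins. Let $\mathcal H_r$ be the experiment that answers the first $r$ queries by the YES rule and all later queries by the NO rule. We compare $\mathcal H_{r-1}$ with $\mathcal H_r$.

Run the two experiments identically until query $r$, including the level of the node it names. The two rules agree unless the layer has class $k$ and the node has level at least $k-1$. In that case all new children have levels in $\{k-1,k\}$ under both rules. Condition on all levels drawn so far in both experiments, including those of the new children.

All remaining levels follow the NO rule in both experiments, so we may generate them in advance. Couple the subtrees of the new children independently, as above. Make everything outside these subtrees identical.

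The algorithm reads at most $V=q\Delta$ colours, which we expose one at a time. Fix $t\le V$. A possible view $\chi$ of the first $t-1$ colours determines the next node $x(\chi)$ to be read. Let $E_\chi$ be the event that both forests agree with $\chi$. These events are disjoint for distinct views. By Lemma 11 and the independence of the subtrees, the first disagreement occurs at read $t$ with probability
$$\sum_\chi\Pr[E_\chi\cap D_{x(\chi)}]\le g^{1-k}\sum_\chi\Pr[E_\chi]\le g^{1-k}.$$

Summing over $t$ and $r$, the advantage under the ideal oracle is at most $qVg^{1-k}$. Applying Lemma 10 to both distributions adds at most $6gV^2/N\le6V^2g^{1-k}$. ∎

### 3.4 From block queries to probes

**Lemma 13.** Distinguishing YES from NO with advantage $1/4$ requires $\Omega(g^{(k-1)/2}/(\Delta f))$ probes.

*Proof.* Consider an algorithm with $Q\le g^{(k-1)/2}/(\Delta f)$ probes. Then $Q\Delta\le n/4$. We simulate it with block queries, assigning set names only when they are needed.

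A probe to an element takes at most $f$ block queries, one per layer. Each set found that has no name yet receives a uniformly random unused index in its layer. A probe to an already assigned set name needs no query.

For a probe to an unassigned set name, query uniformly random elements in that layer until the returned block is an unnamed set, and give it that name. Sets in a layer have equal sizes, so the result is uniform among the unnamed sets, as required. The sets of the layer cover at least $3n/4$ elements, and at most $Q$ of them have names. Each trial therefore succeeds with probability at least $1/2$.

The simulation is exact and uses at most $fQ$ block queries in expectation. Stopping it after $100fQ$ queries changes each acceptance probability by at most $0.01$. Lemma 12 gives
$$1/4\le0.02+7(100fQ)^2\Delta^2g^{1-k},$$
and the bound follows. ∎

By Lemma 9, an $\alpha$-estimator for $\mathrm{OPT}$ or $\mathrm{OPT}^*$ gives advantage at least $1/4$: accept when its output is at most $10\alpha z$.

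Now take an LCA that, with probability at least $2/3$, describes a cover of size at most $3\alpha\,\mathrm{OPT}$. By Markov's inequality, this includes both kinds of LCA in Theorem 2. With probability at least $0.66$, the described family has size at most $3\alpha z$ under YES. With probability at least $0.66$, it has size at least $40\alpha z$ under NO.

Since $m\le nf\le z\Delta f$, querying $O(\Delta f)$ uniformly random sets separates these two sizes with error at most $0.01$. This gives advantage at least $1/4$. By Lemma 13 and (9), the probe complexity in all cases is at least
$$\Omega\Big(\frac{g^{(k-1)/2}}{\Delta^2f^2}\Big)\ \ge\ \Delta^{-3}f^{(k-9)/4}\ \ge\ \Delta^{-3}f^{k/6}.\tag{11}$$
The parameter $N$ can be arbitrarily large, and the choice $N=g^ks_0$ gives $n\le\Delta^2f^k$. This proves Theorem 2. ∎

## 4. Proof of Corollary 4

Dominating set is set cover by closed neighbourhoods, with $\Delta=f=d+1$. Theorem 1 gives the upper bound in (a).

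For the lower bound, use the instances of Section 3 with $\Delta=f=\lfloor\sqrt d\rfloor$. Take the incidence graph and add $\lceil m/d\rceil\le2u+1\le z$ hub vertices. Divide the set names into fixed groups of size at most $d$, and join each group to its own hub. The resulting graph has maximum degree at most $d$ and $O(z\Delta f)$ vertices. Each probe to it can be simulated with at most one probe to the instance.

A set cover together with the hubs is a dominating set. Conversely, a dominating set yields a cover of no greater size: drop the hubs and replace each element vertex by a set containing it. By Lemma 9, the domination number is therefore at most $2z$ under YES and at least $40\alpha z$ under NO, each with probability at least $0.99$.

The argument leading to (11) now applies, with random vertices sampled in place of random sets. Since $k\ge30$, it gives $\Delta^{k/6-3}=d^{\Omega(\log d/\log\alpha)}$ probes.

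For (b), each round of the process in Section 2.2 takes two rounds of communication. Sets send their weights and their variables $r_{S,t}$ to their elements. Elements reply with their status at each tick. With $\Delta=f=d+1$ and $\alpha=\ln\Delta+(\ln\Delta)^{0.9}$, we have $R=O((\log d/\log\log d)^2)$, and (8) gives the ratio. ∎
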